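\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\bf C}}
\newcommand{\MA}{{\rm MA}}
\newcommand{\PSH}{{\rm PSH}}
\newcommand{\calH}{{\cal H}}
\newcommand{\calS}{{\cal S}}
\newcommand{\calF}{{\cal F}}
\newcommand{\calE}{{\cal E}}
\newcommand{\calN}{{\cal N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wto}{\overset{\ast}{\rightharpoonup}}

\begin{document}

\title{Minimal blowup mass and failure of mass quantization for the complex Monge-Amp\`ere mean field equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study blowup of solutions to the complex Monge-Amp\`ere mean field equation on a strictly pseudoconvex domain in $\C^n$.
Each interior blowup point carries mass at least $(n+1)^n$. For Lipschitz weights there is no boundary blowup, and blowup at the critical mass leads to the pluricomplex Green function, as conjectured by Berman and Berndtsson.
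The Li-Shafrir quantization fails for every $n\geq 2$: for one continuous weight, every number $m\geq 4(n+1)^n$ is a blowup mass.
\end{abstract}

\section{Introduction}

This paper is concerned with non-compact sequences of solutions to
\begin{equation}
(dd^cu)^n=\lambda Ve^{-u}dz \quad \mbox{in $\Omega$}, \qquad u=0 \quad \mbox{on $\partial\Omega$}.
 \label{eq:main}
\end{equation}
Here $\Omega\subset\C^n$ is a bounded strictly pseudoconvex domain with smooth boundary, $dz$ is the Lebesgue measure, $\lambda\geq 0$ is a constant, and $0<V\in C(\bar\Omega)$.
We take $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$, so that $(dd^c\log|z|^2)^n=\delta_0$, and write $\MA(u)=(dd^cu)^n$.
A solution is a plurisubharmonic (psh) function, continuous on $\bar\Omega$, which satisfies (\ref{eq:main}) in the sense of Bedford and Taylor. Its mass is $\int_\Omega\MA(u)$.
For $V=1$ the form $dd^cu$ is a K\"ahler-Einstein metric of positive Ricci curvature, see \cite{bb22, gky13}.

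If $n=1$, then (\ref{eq:main}) is the mean field equation of point vortices \cite{clmp92}, and its blowup is well understood.
Interior blowup points are finite in number \cite{bm91}.
By the theorem of Li and Shafrir \cite{ls94}, which needs only the continuity of $V$, the mass at each of them is an integer multiple of $2$ (of $8\pi$ in the usual normalization).
For smooth $V$ there is no boundary blowup, each mass equals $2$, and the limit is a sum of Green functions \cite{ns90, yyl99, mw01}.

In higher dimensions the place of $2$ is taken by $(n+1)^n$, the mass of the Fubini-Study potential $(n+1)\log(1+|z|^2)$.
Berman and Berndtsson \cite{bb22} solved (\ref{eq:main}), with $V=1$, for each mass less than $(n+1)^n$ by maximizing a Moser-Trudinger functional.
They then let the mass tend to $(n+1)^n$. Assuming that there is no boundary blowup, they showed that the maximizers either are compact or converge to a solution of $\MA(u)=(n+1)^n\delta_p$ with the least possible singularity exponent.
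They conjectured that this limit is $(n+1)G(\cdot,p)$, where $G$ is the pluricomplex Green function \cite[Section 1.1]{bb22}.
Singularities with least exponent were later described by Rashkovskii \cite{ra15}, using an inequality of Demailly and Pham \cite{dp14}.
In the ball with $V=1$, the mass is less than $(n+1)^n$ \cite{li16}, and all solutions have recently been shown to be radial \cite{cm26, dwwz26}.
For general solutions, the integrability theorem of \cite{ackpz09} gives only the smaller threshold $n^n$.
To our knowledge, the sharp threshold, the possibility of boundary blowup, and the validity of mass quantization have remained open for $n\geq 2$.

To state our results, we use the Lelong number and the singularity exponent of a psh function $\varphi$,
\[
\nu(\varphi,p)=\liminf_{z\rightarrow p}\frac{\varphi(z)}{\log|z-p|^2}, \quad
c(\varphi,p)=\sup\{t\geq 0 \mid \mbox{$e^{-t\varphi}$ is integrable near $p$}\}.
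\]
Then $G(\cdot,p)$ is the largest negative psh function on $\Omega$ with Lelong number at least $1$ at $p$, and $\MA(G(\cdot,p))=\delta_p$ \cite{de87}.

Let $(\lambda_k,u_k)$ be solutions of (\ref{eq:main}) with bounded masses.
Since $u_k\leq 0$, the numbers $\lambda_k$ are bounded.
Along a subsequence (see Lemma \ref{lem:limit}) we have
\begin{equation}
\lambda_k\rightarrow\lambda_0, \quad u_k\rightarrow u \ \ \mbox{in $L^1_{loc}(\Omega)$}, \quad \MA(u_k)\wto\sigma \ \ \mbox{in ${\cal M}(\bar\Omega)$},
 \label{eq:conv}
\end{equation}
where $u$ is psh and ${\cal M}(\bar\Omega)$ is the dual of $C(\bar\Omega)$. We put
\[
m(p)=\sigma(\{p\}), \qquad \calS=\{p\in\bar\Omega \mid m(p)>0\}.
\]

\begin{thm}
Under (\ref{eq:conv}) the following properties hold.
\begin{itemize}
\item[(i)] The set $\calS$ is finite, and $\{u_k\}$ is locally uniformly bounded in $\bar\Omega\setminus\calS$.
\item[(ii)] Every $p\in\calS\cap\Omega$ satisfies
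\[
c(u,p)\leq\frac{n}{n+1}, \qquad m(p)\geq (n+1)^n.
\]
If $m(p)=(n+1)^n$, then $\nu(u,p)=n+1$.
\item[(iii)] If $V$ is Lipschitz continuous, then $\calS\subset\Omega$.
\item[(iv)] If $\emptyset\neq\calS\subset\Omega$, then $\lambda_0=0$, $u_k\rightarrow u$ locally uniformly in $\bar\Omega\setminus\calS$, and
$\MA(u)=\sigma=\sum_{p\in\calS}m(p)\delta_p$.
\end{itemize}
 \label{thm:1}
\end{thm}

The boundary condition is essential in (ii). The functions $2\sum_j\log(\ve^2+|z_j|^2)$ solve the differential equation with $V=1$ and concentrate the mass $2^nn!$ at the origin, which is less than $(n+1)^n$ for $n\geq 2$.

Theorem \ref{thm:1} yields the conjecture of \cite{bb22}, for arbitrary solutions and with no hypothesis on their behavior near $\partial\Omega$.

\begin{thm}
Let $V$ be Lipschitz continuous, and let the masses of the solutions $u_k$ tend to $M\leq (n+1)^n$.
Then, along a subsequence, either $u_k$ converges uniformly to a solution of (\ref{eq:main}) of mass $M$, or $M=(n+1)^n$ and there is $p\in\Omega$ such that
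\[
u_k\rightarrow (n+1)G(\cdot,p) \quad \mbox{locally uniformly in $\bar\Omega\setminus\{p\}$}.
\]
 \label{thm:2}
\end{thm}

These statements agree with the case $n=1$, and one may expect $m(p)$ to be a multiple of $(n+1)^n$.
This is false in every domain, even for one fixed weight.

\begin{thm}
Let $n\geq 2$, $p\in\Omega$ and $\eta>0$.
There exists $V\in C(\bar\Omega)$, with $|\log V|\leq\eta$ and $V=1$ outside $B(p,\eta)$, such that for every real number $m\geq 4(n+1)^n$ problem (\ref{eq:main}) has solutions $(\lambda_k,u_k)$ with
\[
\MA(u_k)\wto m\delta_p \quad \mbox{in ${\cal M}(\bar\Omega)$}.
\]
 \label{thm:3}
\end{thm}

We do not determine which masses between $(n+1)^n$ and $4(n+1)^n$ occur. Nor do we decide whether $m(p)>(n+1)^n$ is possible for smooth $V$.

The key to Theorem \ref{thm:1} (ii) is that solutions satisfy the Moser-Trudinger inequality in the reverse direction.
For a bounded hyperconvex domain $D$, let $\calH(D)$ be the set of $v\in\PSH(D)\cap C(\bar D)$ which vanish on $\partial D$ and have finite mass.

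\begin{pro}
Let $v\in\calH(D)$ have mass $M>0$, and put $Z=\int_De^{-v}dz$ and $\mu=Z^{-1}e^{-v}dz$.
Assume $K^{-1}\mu\leq M^{-1}\MA(v)\leq K\mu$ for some $K\geq 1$. Then
\begin{equation}
\frac{1}{(n+1)K^2}\int_D(-v)\,d\mu\leq\log Z+\log\calN(\mu),
 \label{eq:reverse}
\end{equation}
where $\calN(\mu)$ is the supremum of $|\int_Dg\,d\mu|^2$ over holomorphic $g$ with $\int_D|g|^2dz\leq 1$.
 \label{pro:1}
\end{pro}

The solutions of Theorem \ref{thm:3} have a profile different from the Fubini-Study potential.
For $a>2$ we put, on $Y=(\C\setminus\{0\})\times\C^{n-1}$,
\begin{equation}
h(\xi,\zeta)=|\xi|^{2a}+|\xi|^{-2a}+|\zeta|^2, \quad \ell=\log h, \quad U=(n+1)\ell.
 \label{eq:model}
\end{equation}
The mass of $U$ is $2a(n+1)^n$, which varies continuously with $a$. We need the following rigidity of this profile.

\begin{pro}
For a sequence $L\rightarrow\infty$, let $v_L$ be continuous on $\{\ell\leq L\}$ and psh in its interior. Assume
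\[
|v_L-U|\leq C_0, \quad (1-r_L)^n\MA(U)\leq\MA(v_L)\leq(1+r_L)^n\MA(U),
\]
where $r_L\geq 0$ and $Lr_L\rightarrow 0$.
Then there is a constant $c_0$ such that, along a subsequence,
\[
|v_L-U-c_0|\leq 5C_0\,\ell/L+o(1) \quad \mbox{uniformly on $\{\ell\leq L\}$}.
\]
 \label{pro:2}
\end{pro}

Let us outline the arguments.
We first bound $u_k$ from below by logarithms of holomorphic functions, which gives Theorem \ref{thm:1} (i).
Near an interior point of $\calS$ we apply Proposition \ref{pro:1} to a sublevel set of $u_k$. There $\calN(\mu)$ stays bounded, and (\ref{eq:reverse}) forces $\int e^{-tu_k}\rightarrow\infty$ for all $t>n/(n+1)$.
The mass bound and its equality case then follow from \cite{dp14}, as in \cite{ra15}.
Boundary blowup is excluded by a Pohozaev identity.
For Theorem \ref{thm:3} we place the profile $U$ in a thin tube around the conic $z_1z_2=\ve^2$, $z_3=\cdots=z_n=0$.
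By Proposition \ref{pro:2} the boundary condition changes it there almost by a constant, and the remaining error is absorbed into $V$.

The paper has six sections and an appendix.
Section \ref{sec:pre} collects tools, and Section \ref{sec:p1} proves Proposition \ref{pro:1}.
Theorems \ref{thm:1} and \ref{thm:2} are obtained in Section \ref{sec:t1}.
Proposition \ref{pro:2} and Theorem \ref{thm:3} are proved in Sections \ref{sec:p2} and \ref{sec:t3}.
The appendix contains the proof of a known convexity lemma.

\section{Preliminaries}\label{sec:pre}

We use freely the Bedford-Taylor theory and Hartogs' lemma (see \cite{gz17}), as well as the $L^2$ theorems of H\"ormander and Ohsawa-Takegoshi.
We fix a smooth strictly psh defining function $\rho$ of $\Omega$, and do not relabel subsequences.
The following four results will be quoted.

\medskip
(A) \cite{ko98, gkz08}. Let $D$ be a smoothly bounded strictly pseudoconvex domain, $q>1$, and $0\leq f\in L^q(D)$.
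There is a unique $w\in\calH(D)$ with $\MA(w)=f\,dz$, and $\|w\|_\infty\leq C(D,q)\|f\|_q^{1/n}$.
If $f$ ranges in a bounded subset of $L^\infty(D)$, these solutions are equicontinuous.

\medskip
(B) \cite{ce04}. Let $\calE_0(D)$ be the class of bounded psh functions with zero boundary values and finite mass on a bounded hyperconvex domain $D$.
Let $\calF(D)$ be the class of limits of decreasing sequences in $\calE_0(D)$ with bounded masses. The operator $\MA$ extends to $\calF(D)$, continuously along such sequences, and $\nu(\varphi,p)^n\leq\MA(\varphi)(\{p\})$ for $\varphi\in\calF(D)$.
Integration by parts is valid in $\calE_0(D)$. It implies
\begin{equation}
\int_D(-\chi)\MA(\psi')\leq\int_D(-\chi)\MA(\psi)
 \label{eq:mono}
\end{equation}
if $\psi\leq\psi'$ are in $\calE_0(D)$ and $\chi\leq 0$ is psh. It also implies that the energy $E(\psi)=\frac{1}{n+1}\int_D\psi\,\MA(\psi)$ is concave:
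\begin{equation}
E(\psi')-E(\psi)\leq\int_D(\psi'-\psi)\MA(\psi), \quad \psi,\psi'\in\calE_0(D).
 \label{eq:concave}
\end{equation}

\medskip
(C) \cite{dk01}. Skoda's inequality $c(\varphi,p)\geq 1/\nu(\varphi,p)$ holds.
If psh functions $\varphi_k$ converge to $\varphi$ in $L^1_{loc}$, and $0<t<c(\varphi,x)$ for all $x$ in a compact set, then $e^{-t\varphi_k}\rightarrow e^{-t\varphi}$ in $L^1$ near this set.

\medskip
(D) \cite{dp14}. Let $\varphi\in\calF(D)$, and let $e_j$ be the Lelong number of $(dd^c\varphi)^j$ at $p$, so that $e_0=1$, $e_1=\nu(\varphi,p)$ and $e_n=\MA(\varphi)(\{p\})$. If $e_1>0$, then
\[
c(\varphi,p)\geq\sum_{j=0}^{n-1}e_j/e_{j+1}.
\]

In the next two lemmas $D$ is an arbitrary open subset of $B(0,R)$, and $C$ depends only on $n$, $R$ and $q$.

\begin{lem}
Let $v,v'\in\PSH(D)\cap C(\bar D)$, $q>1$ and $0\leq f\in L^q(D)$.
If $\MA(v)\leq\MA(v')+f\,dz$ in $D$ and $v\geq v'$ on $\partial D$, then $v\geq v'-C\|f\|_q^{1/n}$ in $D$.
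 \label{lem:stab}
\end{lem}

\begin{proof}
Extend $f$ by zero, and let $w$ be given by (A) in $B(0,R)$.
Then $\MA(v'+w)\geq\MA(v)$ in $D$ and $v'+w\leq v$ on $\partial D$. The comparison principle gives $v'+w\leq v$.
\end{proof}

The following bound is in the spirit of the weighted estimates of \cite{dl17}.

\begin{lem}
Let $v\in\PSH(D)\cap C(\bar D)$ satisfy $\MA(v)\leq\Lambda e^{-v}dz$ in $D$ and $v\geq -A$ on $\partial D$, where $A\geq 0$.
Let $s>2$, and let $g$ be holomorphic near $\bar D$ with $|g|\leq 1$ on $\bar D$. Then
\[
v\geq\frac{\log|g|^2}{s-2}-A-C\left(\Lambda^2\int_D|g|^2e^{-sv}dz\right)^{1/(2n)} \quad \mbox{in $D$}.
\]
 \label{lem:weight}
\end{lem}

\begin{proof}
Put $v'=(s-2)^{-1}\log|g|^2-A$ and $D'=\{z\in D \mid v<v'\}$.
Then $v'$ is finite and continuous on $\overline{D'}$, and $v\geq v'$ on $\partial D'$.
In $D'$ we have $e^{-2v}\leq|g|^2e^{-sv}$. Apply Lemma \ref{lem:stab} in $D'$ with $q=2$.
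\end{proof}

\begin{lem}
Let $D$ be $\Omega$ or a ball, $v_k\in\calH(D)$, and $\MA(v_k)\wto\sigma$ in ${\cal M}(\bar D)$.
Then a subsequence converges in $L^1_{loc}(D)$ to some $v\in\calF(D)$, and
\[
\nu(v,x)^n\leq\MA(v)(\{x\})\leq\sigma(\{x\}), \quad x\in D.
\]
 \label{lem:limit}
\end{lem}

\begin{proof}
We have $\int_D|v_k|^ndz\leq C\int_D\MA(v_k)$ by \cite{bl93}, so a subsequence has a psh limit $v$.
The functions $w_k=(\sup_{j\geq k}v_j)^*$ satisfy $v_k\leq w_k\leq 0$. Hence they lie in $\calE_0(D)$ and have bounded masses. They decrease to $v$, so $v\in\calF(D)$.
Let $d>{\rm diam}\,D$ and $\chi_\ve=\max\{\ve\log(|z-x|/d),-1\}$. By (\ref{eq:mono}),
\[
\MA(v)(\{x\})\leq\liminf_{k\rightarrow\infty}\int_D(-\chi_\ve)\MA(w_k)\leq\int_{\bar D}(-\chi_\ve)\,d\sigma.
\]
The right-hand side tends to $\sigma(\{x\})$ as $\ve\downarrow 0$. The remaining inequality is contained in (B).
\end{proof}

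The last lemma is a form of Berndtsson's theorem \cite{be09}. Since our weights are only continuous, a proof is included in the appendix.

\begin{lem}
Let $D$ be a bounded pseudoconvex domain, and $\mu$ a probability measure on $D$ with bounded density.
Let $v_t(z)$ be continuous on $\bar D\times{\bf R}$, and assume that $(z,\tau)\mapsto v_{{\rm Re}\,\tau}(z)$ is psh in $D\times\C$. Put
\[
N(t)=\sup\left\{\left|\int_Dg\,d\mu\right|^2 \ \Big| \ \mbox{$g$ holomorphic},\ \int_D|g|^2e^{-v_t}dz\leq 1\right\}.
\]
Then $\log N(t)$ is convex.
 \label{lem:convex}
\end{lem}

\section{Proof of Proposition \ref{pro:1}}\label{sec:p1}

We join $v$ to $0$ by a path to which Lemma \ref{lem:convex} applies.
Convexity of Bergman kernels along such paths was used in \cite[Section 2]{bb22} to prove Moser-Trudinger inequalities. Here evaluation at a point is replaced by integration against $\mu$.
The path is a Legendre transform of envelopes, as in \cite{dr16}.

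Let $s_0=-\min v$. For $0\leq s\leq s_0$, let $\psi_s$ be the largest psh function in $D$ below $\min\{v+s,0\}$.
Since $v\leq\psi_s\leq 0$, Walsh's continuity theorem gives $\psi_s\in\calH(D)$. Moreover,
\[
\psi_0=v, \quad \psi_{s_0}=0, \quad \|\psi_s-\psi_{s'}\|_\infty\leq|s-s'|.
\]
The function $\psi_s-s$ is the envelope of $\min\{v,-s\}$, so it is at most $v$ and non-increasing in $s$.
Hence the contact sets
\[
\Gamma_s=\{z\in D \mid \psi_s(z)=v(z)+s\}
\]
decrease with $s$, and $\Gamma_0=D$. We put $\vartheta(z)=\sup\{s\in[0,s_0] \mid z\in\Gamma_s\}$.

\begin{lem}
We have
\[
\frac{1}{n+1}\int_D(-v)\MA(v)\leq\int_D\vartheta\,\MA(v).
\]
 \label{lem:speed}
\end{lem}

\begin{proof}
Let $0\leq s<s'\leq s_0$. Then $\psi_s\not\equiv 0$, so $\psi_s<0$ in $D$.
The measure $\MA(\psi_s)$ is carried by the set where $\psi_s$ touches its obstacle, that is, by $\Gamma_s$.
Demailly's inequality $\MA(\max\{\varphi,\varphi'\})\geq 1_{\{\varphi\geq\varphi'\}}\MA(\varphi)$, with $\varphi=\psi_s$ and $\varphi'=v+s$, therefore gives
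\[
\MA(\psi_s)\leq 1_{\Gamma_s}\MA(v).
\]
By (\ref{eq:concave}) it follows that $E(\psi_{s'})-E(\psi_s)\leq(s'-s)\MA(v)(\Gamma_s)$.
We sum over a partition of $[0,s_0]$ and let its mesh tend to zero. The result is
\[
-E(v)\leq\int_0^{s_0}\MA(v)(\Gamma_s)\,ds=\int_D\vartheta\,\MA(v). \qedhere
\]
\end{proof}

\noindent{\it Proof of Proposition \ref{pro:1}.}
The function
\[
v_t(z)=\sup_{0\leq s\leq s_0}\{\psi_s(z)-(1-t)s\}
\]
is continuous, and $v_{{\rm Re}\,\tau}(z)$ is a supremum of psh functions of $(z,\tau)$. So Lemma \ref{lem:convex} applies.
We have $v_0=v$, $v_1=0$, and $v_t\geq v+t\vartheta$ for $t\geq 0$.

In particular $N(1)=\calN(\mu)$. The Schwarz inequality gives $N(0)=1/Z$, the supremum being attained by a constant.
Testing with constants also gives
\[
N(t)\geq\left(\int_De^{-v_t}dz\right)^{-1}\geq N(0)\left(\int_De^{-t\vartheta}d\mu\right)^{-1}, \quad t\geq 0.
\]
By convexity, for $0<t<1$,
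\[
\log\calN(\mu)+\log Z\geq\frac{\log N(t)-\log N(0)}{t}\geq-\frac1t\log\int_De^{-t\vartheta}d\mu.
\]
The right-hand side tends to $\int_D\vartheta\,d\mu$ as $t\downarrow 0$. Finally, Lemma \ref{lem:speed} and the hypothesis on $\MA(v)$ yield
\[
\int_D\vartheta\,d\mu\geq\frac{1}{KM}\int_D\vartheta\,\MA(v)\geq\frac{1}{(n+1)K^2}\int_D(-v)\,d\mu.
\]
This proves (\ref{eq:reverse}). \qed

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:t1}

Throughout this section we assume (\ref{eq:conv}), and constants are independent of $k$.

\begin{lem}
Property (i) of Theorem \ref{thm:1} holds.
 \label{lem:i}
\end{lem}

\begin{proof}
Take a ball $\hat B\supset\bar\Omega$, and let $\hat u_k\in\calH(\hat B)$ solve $\MA(\hat u_k)=1_\Omega\MA(u_k)$.
By comparison, $\hat u_k\leq u_k$ in $\Omega$. By Lemma \ref{lem:limit}, every subsequence has a further subsequence along which $\hat u_k$ converges to some $\hat u$. It suffices to prove the bounds along such subsequences.

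Let $x\in\bar\Omega$ satisfy $m(x)<4^{-n}$. This excludes only finitely many points.
Lemma \ref{lem:limit} gives $\nu(\hat u,x)<1/4$. By (C), $e^{-4\hat u_k}$ is bounded in $L^1$ on a ball around $x$.
Let $\chi$ be a cut-off function supported in this ball and equal to $1$ near $x$.
H\"ormander's theorem provides $w_k$ with
\[
\bar\partial w_k=\bar\partial\chi, \qquad \int_{\hat B}|w_k|^2|z-x|^{-2n}e^{-4\hat u_k}dz\leq C.
\]
Then $w_k(x)=0$, and the holomorphic function $g_k=\chi-w_k$ satisfies
\[
g_k(x)=1, \qquad \int_{\hat B}|g_k|^2dz+\int_\Omega|g_k|^2e^{-4u_k}dz\leq C.
\]
Hence $|g_k|+|\nabla g_k|\leq C_1$ on a ball containing $\bar\Omega$, and $|g_k|\geq 1/2$ in a fixed neighborhood of $x$.
Lemma \ref{lem:weight}, with $D=\Omega$, $A=0$, $s=4$ and $g=g_k/C_1$, bounds $u_k$ from below in this neighborhood.

In particular $\sigma$ has a bounded density near $x$, so $m(x)=0$. Thus $\calS=\{x \mid m(x)\geq 4^{-n}\}$, and the lemma follows.
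\end{proof}

\begin{lem}
Property (ii) of Theorem \ref{thm:1} holds.
 \label{lem:ii}
\end{lem}

\begin{proof}
Let $p\in\calS\cap\Omega$. We have $\nu(u,p)\geq 1/2$, for otherwise $e^{-u_k}$ would be bounded in $L^2$ near $p$ by (C), and $m(p)=0$.
So $u(p)=-\infty$. By Hartogs' lemma, for each $T>0$ there is a ball $B_T$ centered at $p$ such that
\begin{equation}
u_k<-T \quad \mbox{in $B_T$ for all large $k$}.
 \label{eq:hartogs}
\end{equation}

Suppose $c(u,p)>n/(n+1)$. Fix $t$ with $n/(n+1)<t<\min\{1,c(u,p)\}$, and then $K>1$ with
\[
\alpha\equiv\frac{1}{(n+1)K^2}-(1-t)>0.
\]
Choose a ball $B\subset\subset\Omega$ centered at $p$ such that $\bar B\cap\calS=\{p\}$, $\max_{\bar B}V\leq K\min_{\bar B}V$, and $c(u,\cdot)>t$ on $\bar B$.
By Lemma \ref{lem:i} there is $A>0$ with $u_k>-A$ on $\partial B$.
For large $k$, let $D_k$ be the component of $B\cap\{u_k<-A\}$ which contains $B_A$.
It is hyperconvex, and $v_k=u_k+A\in\calH(D_k)$ satisfies the hypothesis of Proposition \ref{pro:1}.
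We denote the corresponding quantities by $Z_k$ and $\mu_k$, and put $I_k=\int(-v_k)\,d\mu_k$.

Let $B'$ be the ball concentric with $B_A$ of half the radius.
We have $Z_k\geq|B_A|$, so the density of $\mu_k$ is bounded in $D_k\setminus B'$ by Lemma \ref{lem:i}.
Hence every holomorphic $g\in L^2(D_k)$ satisfies
\[
\left|\int_{D_k}g\,d\mu_k\right|\leq\sup_{B'}|g|+C\int_{D_k}|g|\,dz\leq C\|g\|_{L^2(D_k)}.
\]
Thus $\calN(\mu_k)\leq C$. Jensen's inequality and (\ref{eq:reverse}) now give
\begin{equation}
\log\int_{D_k}e^{-tv_k}dz=\log Z_k+\log\int_{D_k}e^{(1-t)v_k}d\mu_k\geq\log Z_k-(1-t)I_k\geq\alpha I_k-C.
 \label{eq:jensen}
\end{equation}
For every $T>A$ we have $\liminf_k\mu_k(B_T)\geq m(p)/(K\sigma(\bar\Omega))$. Therefore $I_k\rightarrow\infty$ by (\ref{eq:hartogs}).
Then (\ref{eq:jensen}) shows $\int_Be^{-tu_k}dz\rightarrow\infty$, which contradicts (C). Hence $c(u,p)\leq n/(n+1)$.

By (D), the inequality of arithmetic and geometric means, and Lemma \ref{lem:limit},
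\[
\frac{n}{n+1}\geq c(u,p)\geq\sum_{j=0}^{n-1}\frac{e_j}{e_{j+1}}\geq n\,e_n^{-1/n}\geq n\,m(p)^{-1/n}.
\]
So $m(p)\geq(n+1)^n$. If equality holds, all the ratios $e_j/e_{j+1}$ equal $1/(n+1)$, and in particular $e_1=n+1$.
\end{proof}

We turn to the boundary. Let $dS$ be the volume form $d^c\rho\wedge(dd^c\rho)^{n-1}$ on $\partial\Omega$.
Identity (\ref{eq:poh}) below is the Pohozaev identity for $\MA$, cf.\ \cite{li16}. The use of such identities against boundary blowup is known for other mean field equations, see \cite{rw08}.

\begin{lem}
Let $v\in\calH(\Omega)\cap C^\infty(\bar\Omega)$, and write $dv=\gamma\,d\rho$ on $\partial\Omega$, where $\gamma\geq 0$.
For a holomorphic vector field $X=\sum_jX^j\partial/\partial z_j$ on $\C^n$ and a psh function $\psi\in C^\infty(\bar\Omega)$ we have
\begin{align}
\frac{n+1}{n}\int_\Omega(Xv)\,\MA(v)&=\int_{\partial\Omega}(X\rho)\,\gamma^{n+1}dS,
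 \label{eq:poh}\\
\int_\Omega\psi\,\MA(v)&\leq\int_{\partial\Omega}\psi\,\gamma^ndS.
 \label{eq:sweep}
\end{align}
\end{lem}

\begin{proof}
Put $\beta=dd^cv$. On $\partial\Omega$ the forms $-\frac{i}{2\pi}\partial v\wedge\beta^{n-1}$ and $d^cv\wedge\beta^{n-1}$ both restrict to $\gamma^ndS$.
The form $\partial v\wedge\beta^n$ vanishes for degree reasons. Contracting it with $X$ gives
\[
(Xv)\beta^n=\frac{in}{2\pi}\,\partial v\wedge\bar\partial(Xv)\wedge\beta^{n-1}.
\]
Therefore
\[
d\left(-\frac{i}{2\pi}(Xv)\,\partial v\wedge\beta^{n-1}\right)=\frac{n+1}{n}(Xv)\beta^n,
\]
and (\ref{eq:poh}) follows from Stokes' theorem.
Two integrations by parts show that the right-hand side of (\ref{eq:sweep}) exceeds the left-hand side by $\int_\Omega(-v)\,dd^c\psi\wedge\beta^{n-1}\geq 0$.
\end{proof}

\begin{lem}
Property (iii) of Theorem \ref{thm:1} holds.
 \label{lem:iii}
\end{lem}

\begin{proof}
Since $\calS$ is finite, there is a holomorphic polynomial vector field $X$ with $X\rho=1$ on $\calS\cap\partial\Omega$.
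We write ${\rm div}(fX)=\sum_j\partial(fX^j)/\partial z_j$.

{\it Step 1}. We replace $u_k$ by a smooth function. Fix $k$.
The subharmonic function $u_k$ lies between a multiple of $\rho$ and $0$. So $\Delta u_k$ has finite mass, and $u_k\in H_0^1(\Omega)$.
Thus $f=\lambda_kVe^{-u_k}$ is the limit, uniformly and in $H^1(\Omega)$, of positive functions $f_j\in C^\infty(\bar\Omega)$.
The solutions $w_j\in\calH(\Omega)$ of $\MA(w_j)=f_jdz$ are smooth on $\bar\Omega$ by \cite{ckns85}, and converge uniformly to $u_k$ by Lemma \ref{lem:stab}. Hence
\begin{align*}
\int_\Omega(Xw_j)f_j\,dz&=-\int_\Omega w_j\,{\rm div}(f_jX)\,dz\\
&\rightarrow\int_\Omega(Xu_k)f\,dz=\lambda_k\int_\Omega(e^{-u_k}-1)\,{\rm div}(VX)\,dz.
\end{align*}
The last expression is bounded in $k$, because $V$ is Lipschitz and the masses are bounded.
Take $v_k=w_j$ with $j$ so large that $\|w_j-u_k\|_\infty+\|f_j-f\|_\infty\leq 1/k$ and the first integral is within $1$ of its limit.
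Then $\MA(v_k)\wto\sigma$. Writing $dv_k=\gamma_kd\rho$ on $\partial\Omega$, we obtain from (\ref{eq:poh})
\begin{equation}
\int_{\partial\Omega}{\rm Re}(X\rho)\,\gamma_k^{n+1}dS\leq C.
 \label{eq:pohbound}
\end{equation}

{\it Step 2}. Fix $\ve>0$ such that $\rho-2\ve|z|^2$ is psh, and put $\rho_x=\rho-\ve|z-x|^2$.
The compact set $\Sigma=\{x\in\partial\Omega \mid {\rm Re}(X\rho)\leq 1/2\}$ does not meet $\calS$.
By Lemma \ref{lem:i} there is $r>0$ such that $v_k$ and the density of $\MA(v_k)$ are bounded in $\Omega\cap B(x,r)$, uniformly for $x\in\Sigma$.
The comparison principle gives $A\rho_x\leq v_k$ in this set for a large constant $A$. Equality holds at $x$, so $\gamma_k\leq A$ on $\Sigma$.
Together with (\ref{eq:pohbound}), this bounds $\gamma_k$ in $L^{n+1}(\partial\Omega)$.

Now let $p\in\partial\Omega$ and $T>0$. We use (\ref{eq:sweep}) with $\psi=e^{T\rho_p}$ and H\"older's inequality, and let $k\rightarrow\infty$:
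\[
m(p)\leq\int_{\bar\Omega}e^{T\rho_p}d\sigma\leq C\,\|e^{-T\ve|z-p|^2}\|_{L^{n+1}(\partial\Omega)}.
\]
Letting $T\rightarrow\infty$ gives $m(p)=0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:1}.}
Only (iv) remains. Let $\emptyset\neq\calS\subset\Omega$.
By (ii) we have $\int_\Omega e^{-u}dz=\infty$. Fatou's lemma and the mass bound give $\lambda_0=0$, and then $\sigma=\sum_pm(p)\delta_p$ by (i).
By (i) and the comparison principle there is $A>0$ such that
\begin{equation}
A\rho\leq u_k\leq 0 \quad \mbox{in a fixed neighborhood of $\partial\Omega$ in $\bar\Omega$}.
 \label{eq:collar}
\end{equation}

Let $Q\subset\Omega\setminus\calS$ be compact, $s>2$, and let $\delta>0$ be small, so that $Q\subset D=\{\rho<-\delta\}$ and $u_k\geq-A\delta$ on $\partial D$.
For $x\in Q$, the Ohsawa-Takegoshi theorem gives $g$ holomorphic in $\Omega$ with
\[
|g(x)|^2=e^{su_k(x)}, \qquad \int_\Omega|g|^2e^{-su_k}dz\leq C(\Omega).
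\]
As $u_k\leq 0$, we have $|g|+|\nabla g|\leq C_\delta$ on $\bar D$. Since $u_k$ is bounded on $Q$, it follows that $|g|\geq|g(x)|/2$ in $B(x,r)\subset D$, where $r=r(Q,s,\delta)>0$.
Lemma \ref{lem:weight} for $g/C_\delta$ and $\lambda_k\rightarrow 0$ yield
\[
u_k(y)\geq\frac{s\,u_k(x)-\log(4C_\delta^2)}{s-2}-A\delta-o(1), \quad y\in B(x,r),
\]
uniformly for $x\in Q$ as $k\rightarrow\infty$.
Choosing first $\delta$ small and then $s$ large, we see that $\{u_k\}$ is equicontinuous on $Q$.
With (\ref{eq:collar}), this gives $u_k\rightarrow u$ locally uniformly in $\bar\Omega\setminus\calS$. In particular $\MA(u)=0$ in $\Omega\setminus\calS$.

Finally, let $B$ be a small ball around $p\in\calS$, and take $T$ with $u_k,u>-T$ near $\partial B$.
Truncation at the level $-T$ does not change the masses of these functions in $B$.
By (\ref{eq:hartogs}), $\max\{u_k,-T\}\rightarrow\max\{u,-T\}$ uniformly near $\bar B$. Hence $\MA(u)(B)=m(p)$. \qed

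\bigskip
\noindent{\it Proof of Theorem \ref{thm:2}.}
We may assume (\ref{eq:conv}). If $\calS=\emptyset$, then $\{u_k\}$ is bounded by Theorem \ref{thm:1} (i) and equicontinuous by (A), so the first alternative holds.
Otherwise Theorem \ref{thm:1} gives $\calS=\{p\}\subset\Omega$, $M=(n+1)^n$, $\MA(u)=(n+1)^n\delta_p$ and $\nu(u,p)=n+1$.
Thus $u\leq(n+1)G(\cdot,p)$, and these two elements of $\calF(\Omega)$ have the same Monge-Amp\`ere measure.
Two ordered elements of $\calF(\Omega)$ with the same measure coincide \cite[Theorem 3.6]{accp09}. The conclusion follows from Theorem \ref{thm:1} (iv). \qed

\section{Proof of Proposition \ref{pro:2}}\label{sec:p2}

For a holomorphic map $f$ into $\C^{n+1}\setminus\{0\}$, the pull-back of the Fubini-Study volume form is
\begin{equation}
\MA(\log|f|^2)=\frac{n!}{\pi^n}\,\frac{|\det(f,\partial_1f,\dots,\partial_nf)|^2}{|f|^{2(n+1)}}\,dz.
 \label{eq:fs}
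\end{equation}
For a local branch of $f=(\xi^a,\xi^{-a},\zeta)$ the determinant is $-2a/\xi$. Hence, with $d\xi\,d\zeta$ the Lebesgue measure on $Y$,
\begin{equation}
\MA(U)=\kappa\,h^{-n-1}|\xi|^{-2}d\xi\,d\zeta, \qquad \kappa=4a^2(n+1)^n\,n!/\pi^n.
 \label{eq:maU}
\end{equation}
Integrating first in $\zeta$, we find
\begin{equation}
\int_Y\MA(U)=\frac{\kappa\pi^{n-1}}{n!}\int_{\C}\frac{d\xi}{|\xi|^2(|\xi|^{2a}+|\xi|^{-2a})^2}=2a(n+1)^n.
 \label{eq:massU}
\end{equation}
The function $h\geq 2$ is an exhaustion of $Y$, and $\omega=dd^c\ell$ is a K\"ahler form by (\ref{eq:maU}).
Let $\Delta_\omega$ be the trace of $dd^c$ with respect to $\omega$.

\begin{lem}
Put $h_0=16n$ and $b=\ell-h_0/h$. On $\{h\geq h_0\}$ we have $0<\ell-1\leq b\leq\ell$ and $\Delta_\omega b\leq 0$.
For small $\eta>0$ the function $U-\eta b$ is psh there, and $\MA(U-\eta b)\geq\MA(U)$.
 \label{lem:barrier}
\end{lem}

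\begin{proof}
Let $P$ be the trace of $d\ell\wedge d^c\ell$ with respect to $\omega$.
The eigenvalues of $dd^c\Phi(\ell)$ with respect to $\omega$ are $\Phi'$, taken $n-1$ times, and $\Phi'+P\Phi''$.
For $\Phi(\ell)=e^\ell$ this gives $(dd^ch)^n=h^n(1+P)\omega^n$. Comparing with (\ref{eq:maU}), we obtain
\[
1+P=\tfrac14h\,(|\xi|^{2a}+|\xi|^{-2a})\geq h/2.
\]
So $P\geq h/4$ on $\{h\geq h_0\}$. Regarded as a function of $\ell$, $b$ satisfies $1\leq b'\leq 2$ and $Pb''\leq-4n$ there.
Hence $\Delta_\omega b=nb'+Pb''<0$. With $\eta'=\eta/(n+1)$ small, the eigenvalues of $dd^c(U-\eta b)$ are positive, and
\[
\MA(U-\eta b)\geq(1-2\eta')^{n-1}(1+(4n-2)\eta')\MA(U)\geq\MA(U). \qedhere
\]
\end{proof}

\noindent{\it Proof of Proposition \ref{pro:2}.}
{\it Step 1}. The inequality for mixed Monge-Amp\`ere measures \cite{di09} states that $\MA(v)\geq f\omega^n$ implies $dd^cv\wedge\omega^{n-1}\geq f^{1/n}\omega^n$. It gives
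\begin{equation}
\Delta_\omega\left(v_L-(1-r_L)U\right)\geq 0
 \label{eq:subh}
\end{equation}
in the sense of distributions.
A subsequence of $v_L$ converges in $L^1_{loc}(Y)$ to a psh function $v$, and $w=v-U$ is bounded with $\Delta_\omega w\geq 0$.
For $\eta>0$, the maximum principle gives $w-\eta b\leq\max_{h=h_0}w$ on $\{h\geq h_0\}$.
Letting $\eta\downarrow 0$, we see that $w$ attains its maximum in $Y$. So $w$ is a constant $c_0$, with $|c_0|\leq C_0$.
By Hartogs' lemma, $v_L-U\leq c_0+o(1)$ on compact sets.

{\it Step 2}. We prove the opposite bound by localizing at a minimum point, as in \cite{bl05}.
Fix $0<\eta<1$, and let $v_L-(1-\eta)U$ attain its minimum $d_L$ over $\{\ell\leq L\}$ at $y_L$.
We claim $\liminf d_L\geq c_0$.

Otherwise $d_L\leq c_0-2\delta$ along a subsequence, for some $\delta>0$.
Then $\eta U(y_L)\leq 2C_0$, so $y_L$ stays in a compact set.
Since $U$ is smooth and strictly psh, there are $r,\alpha>0$ independent of $L$, with $\alpha r^2\leq\delta$, and pluriharmonic polynomials $H_L$ such that
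\[
(1-\eta)U-H_L\geq\alpha|y-y_L|^2 \quad \mbox{on $\overline{B(y_L,r)}$},
\]
with equality at $y_L$.
The psh function $\tilde v_L=v_L-d_L-H_L$ vanishes at $y_L$ and is at least $\alpha r^2$ on $\partial B(y_L,r)$.
On $D_L=B(y_L,r)\cap\{\tilde v_L<\alpha r^2\}$ we have, as $U\geq 0$,
\[
v_L-U\leq v_L-(1-\eta)U\leq d_L+\tilde v_L\leq c_0-\delta.
\]
Hence $|D_L|\rightarrow 0$ by Step 1. The density of $\MA(\tilde v_L)$ is bounded on $D_L$.
Lemma \ref{lem:stab} in $D_L$, with $v'=\alpha r^2$ and $q=2$, gives $\alpha r^2\leq C|D_L|^{1/(2n)}$, a contradiction.

Thus $v_L-U\geq c_0-\eta U-o(1)$. Since $\eta$ is arbitrary, we conclude that
\[
\delta_L\equiv\max_{h\leq h_0}|v_L-U-c_0|+(n+1)Lr_L\rightarrow 0.
\]

{\it Step 3}. Put $\eta_L=2C_0/(L-1)$, so that $\eta_Lb\geq 2C_0$ on $\{\ell=L\}$.
On the boundary of $\{h_0<h<e^L\}$ we then have
\[
(1+r_L)(U-\eta_Lb)+c_0-\delta_L\leq v_L\leq(1-r_L)U+\eta_Lb+c_0+\delta_L.
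\]
Both inequalities extend to the interior by Lemma \ref{lem:barrier}: the left one by the comparison principle, and the right one by (\ref{eq:subh}) and the maximum principle.
As $b\leq\ell$ and $r_LU\leq\delta_L$, the proposition follows. \qed

\section{Proof of Theorem \ref{thm:3}}\label{sec:t3}

After a translation and a dilation we may assume $p=0$ and $\Omega\subset B(0,1)$.
We write $z=(z_1,z_2,z')$ with $z'\in\C^{n-2}$. Fix $a>2$, and put $\alpha=\frac12-\frac1a>0$. For small $\ve>0$ we define
\begin{align*}
&h_\ve=|z_1z_2-\ve^2|^2+|z_1|^{2a}+|z_2|^{2a}+|z'|^2,\\
&U_\ve=(n+1)\log h_\ve, \qquad F_\ve=\kappa\ve^{4a}e^{-U_\ve},
\end{align*}
with $\kappa$ as in (\ref{eq:maU}). Let $v_\ve\in\calH(\Omega)$ solve $\MA(v_\ve)=F_\ve dz$.
Constants below may depend on $a$, but not on $\ve$.

\begin{lem}
We have
\begin{equation}
\ve^{2a}\leq Ch_\ve, \qquad \int_\Omega h_\ve^{-s}dz\leq C_s \quad \mbox{for $0<s<n-1$}.
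 \label{eq:h}
\end{equation}
Moreover, $|v_\ve-U_\ve|\leq C$ in $\Omega$.
 \label{lem:ansatz}
\end{lem}

\begin{proof}
If $|z_1z_2|\geq\ve^2/2$, then $h_\ve\geq 2|z_1z_2|^a\geq 2^{1-a}\ve^{2a}$. Otherwise $h_\ve\geq\ve^4/4$. This gives the first bound.
With $\beta=2s/(n-1)<2$ we have
\[
h_\ve^{-s}\leq|z_1|^{-\beta}\,|z_2-\ve^2/z_1|^{-\beta}\prod_{j\geq 3}|z_j|^{-\beta},
\]
and integrating first in $z_2$ gives the second.

The function $U_\ve$ is psh and of class $C^2$. Put $t=z_1z_2/\ve^2$.
For a local branch of $f=(z_1z_2-\ve^2,z_1^a,z_2^a,z')$, the determinant in (\ref{eq:fs}) is
\[
a\,z_1^{a-1}z_2^{a-1}\left(a(z_1z_2-\ve^2)-2z_1z_2\right).
\]
Therefore
\[
\MA(U_\ve)=J(t)F_\ve\,dz, \qquad J(t)=|t|^{2a-2}\left|t-\tfrac a2(t-1)\right|^2.
\]
We have $|J(t)-1|\leq C(|t-1|+|t-1|^{2a})$ and $\ve^2|t-1|\leq h_\ve^{1/2}$. Using $\ve^{2a}\leq Ch_\ve$ and $a\geq 2+\alpha$, we get
\[
|J(t)-1|F_\ve\leq C\left(\ve^{4a-2}h_\ve^{1/2}+h_\ve^a\right)h_\ve^{-n-1}\leq Ch_\ve^{\alpha-(n-1)}.
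\]
By (\ref{eq:h}) the right-hand side is bounded in $L^q(\Omega)$ for some $q>1$.
Since $U_\ve$ is bounded on $\partial\Omega$, the last assertion follows from Lemma \ref{lem:stab}, applied in both directions.
\end{proof}

For $0\leq T\in L^\infty(\Omega)$ we put $[T]=\|w\|_\infty$, where $w\in\calH(\Omega)$ solves $\MA(w)=T\,dz$.
As in Lemma \ref{lem:stab}, for $v,v'\in\calH(\Omega)$,
\begin{equation}
|\MA(v)-\MA(v')|\leq 2T\,dz \quad \Rightarrow \quad \|v-v'\|_\infty\leq 2[T].
 \label{eq:bracket}
\end{equation}

\begin{lem}
Given $a>2$ and $\delta>0$, there are $\lambda>0$, $0<F\in C(\bar\Omega)$, $v\in\calH(\Omega)$ with $\MA(v)=F\,dz$, and a continuous function $0\leq\chi\leq 1$ with compact support in $B(0,\delta)\setminus\{0\}$, such that
\begin{equation}
|\log(Fe^v/\lambda)|\leq\delta \quad \mbox{on ${\rm supp}\,\chi$}, \qquad \left|\int_{\{\chi=1\}}F\,dz-2a(n+1)^n\right|\leq\delta,
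 \label{eq:core}
\end{equation}
and such that $T=1_{\{\chi<1\}}(F+\lambda e^{-v})$ satisfies
\begin{equation}
\int_\Omega T\,dz\leq\delta, \qquad [T]\leq\delta.
 \label{eq:tail}
\end{equation}
 \label{lem:approx}
\end{lem}

\begin{proof}
We identify $\{z_1\neq 0\}$ with $Y$ by the biholomorphism
\[
\xi=z_1/\ve, \qquad \zeta=\ve^{-a}(z_1z_2-\ve^2,z'),
\]
and put $L=(a-2)\log(1/\ve)$. Then
\[
\ve^{-2a}h_\ve=|\xi|^{2a}+|\xi|^{-2a}|1+e^{-L}\zeta_1|^{2a}+|\zeta|^2, \qquad dz=\ve^{2a(n-1)}|\xi|^{-2}d\xi\,d\zeta.
\]
On $\{|\zeta_1|\leq e^{L/2}\}$, which contains $\{\ell\leq L\}$, it follows from (\ref{eq:maU}) that
\begin{equation}
h_\ve=(1+O(e^{-L/2}))\,\ve^{2a}h, \qquad F_\ve dz=(1+O(e^{-L/2}))\,\MA(U).
 \label{eq:compare}
\end{equation}
In particular $h_\ve\leq 2\ve^{a+2}$ on $\{\ell\leq L\}$, so this set shrinks to the origin as $\ve\rightarrow 0$.
By Lemma \ref{lem:ansatz} and (\ref{eq:compare}), Proposition \ref{pro:2} applies to $v_\ve-2a(n+1)\log\ve$.
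From now on, $\ve\rightarrow 0$ along the resulting subsequence, and $c_0$ is the resulting constant.

Let $0<\theta<1/2$ and $R_\ve=\ve^{2a}e^{\theta L}$. We take
\[
v=v_\ve, \quad F=F_\ve, \quad \lambda=\kappa\ve^{4a}e^{c_0}, \quad \chi=\min\{1,(2-h_\ve/R_\ve)_+\}.
\]
On ${\rm supp}\,\chi\subset\{h_\ve\leq 2R_\ve\}$ we have $|z_1z_2-\ve^2|\leq\ve^ae^{L/2}<\ve^2$ for small $\ve$.
So $z_1\neq 0$ there, (\ref{eq:compare}) applies, and $\ell\leq\theta L+\log 3$.
Hence ${\rm supp}\,\chi$ is a compact subset of $B(0,\delta)\setminus\{0\}$ for small $\ve$. On this set Proposition \ref{pro:2} gives
\[
|\log(Fe^v/\lambda)|=|v_\ve-U_\ve-c_0|\leq C\theta+o(1),
\]
with $C$ independent of $\theta$. We fix $\theta$ so that $C\theta<\delta$.
The set $\{\chi=1\}$ contains $\{\ell\leq\theta L-1\}$, so the integral of $F$ over it tends to $2a(n+1)^n$ by (\ref{eq:massU}) and (\ref{eq:compare}).
Thus (\ref{eq:core}) holds for small $\ve$.

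By Lemma \ref{lem:ansatz} we have $\lambda e^{-v}\leq CF$ and $e^{-L}=\ve^{2a\alpha}\leq Ch_\ve^\alpha$. On $\{\chi<1\}=\{h_\ve>R_\ve\}$ this gives
\[
T\leq C\left(\frac{\ve^{2a}}{h_\ve}\right)^2h_\ve^{-(n-1)}\leq Ce^{-2\theta L}h_\ve^{-(n-1)}\leq Ce^{-\theta L}h_\ve^{\alpha\theta-(n-1)}.
\]
By (\ref{eq:h}), $T\rightarrow 0$ in $L^q(\Omega)$ for some $q>1$ independent of $\ve$. Now (\ref{eq:tail}) follows from (A).
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:3}.}
Let $\{a_k\}$ be dense in $(2,\infty)$. We apply Lemma \ref{lem:approx} successively to $(a_k,\delta_k)$, and obtain $\lambda_k$, $F_k$, $v_k$, $\chi_k$ and $T_k$.
Here $\delta_1$ is as small as we wish, with $e^{5\delta_1}\leq 2$, and $\delta_k\downarrow 0$ is chosen so that $B(0,\delta_{k+1})$ does not meet the supports of $\chi_1,\dots,\chi_k$.
The supports are then pairwise disjoint.

In the Banach space of null sequences in $C(\bar\Omega)$, consider the closed convex set
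\[
{\cal K}=\{w=(w_k) \mid \|w_k\|_\infty\leq 2\delta_k \ \mbox{for all $k$}\}.
\]
For $w\in{\cal K}$ we define
\[
V[w]=\exp\sum_k\chi_k\left(\log(F_ke^{v_k}/\lambda_k)+w_k\right), \qquad f_k[w]=\lambda_kV[w]\,e^{-v_k-w_k}.
\]
The terms of the sum have disjoint supports, and the $k$-th term is bounded by $3\delta_k$ by (\ref{eq:core}).
So $V[w]$ is continuous, $|\log V[w]|\leq 3\delta_1$, and $V[w]=1$ outside $B(0,\delta_1)$.
On $\{\chi_k=1\}$ we have $f_k[w]=F_k$. On $\{\chi_k<1\}$ both $f_k[w]$ and $F_k$ lie between $0$ and $2T_k$.

Let $u_k[w]\in\calH(\Omega)$ solve $\MA(u_k[w])=f_k[w]\,dz$.
By (\ref{eq:bracket}) and (\ref{eq:tail}), the map $w\mapsto(u_k[w]-v_k)$ sends ${\cal K}$ into itself.
Each of its components is continuous by Lemma \ref{lem:stab}, and has relatively compact range by (A). Since $\delta_k\rightarrow 0$, the map itself has these two properties.
Schauder's theorem gives a fixed point $w$. Then $u_k=v_k+w_k$ solves (\ref{eq:main}) with $\lambda=\lambda_k$ and with the same weight $V=V[w]$ for all $k$.

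By (\ref{eq:core}), the measure $\MA(u_k)$ gives $\{\chi_k=1\}\subset B(0,\delta_k)$ a mass within $\delta_k$ of $2a_k(n+1)^n$. By (\ref{eq:tail}), its remaining mass is at most $2\delta_k$.
Given $m\geq 4(n+1)^n$, choose a subsequence with $2a_k(n+1)^n\rightarrow m$. Along it, $\MA(u_k)\wto m\delta_0$. \qed

\appendix

\section{Proof of Lemma \ref{lem:convex}}

We follow the argument of Guan and Zhou \cite{gz15}.
The function $N$ is positive and continuous. It suffices to show that $\log N({\rm Re}\,\tau)$ is subharmonic.
Let $Q\subset\C$ be a disc with center $\tau_0$, and let $g$ be admissible in the definition of $N({\rm Re}\,\tau_0)$.
The Ohsawa-Takegoshi theorem with optimal constant \cite{bl13, gz15} gives $\tilde g$ holomorphic in $D\times Q$, with $\tilde g(\cdot,\tau_0)=g$, such that
\[
\frac{1}{|Q|}\int_QI(\tau)\,d\tau\leq 1, \qquad I(\tau)=\int_D|\tilde g(z,\tau)|^2e^{-v_{{\rm Re}\,\tau}(z)}dz.
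\]
As $\tilde g\in L^2(D\times Q)$ and $\mu$ has a bounded density, $\phi(\tau)=\int_D\tilde g(\cdot,\tau)\,d\mu$ is holomorphic in $Q$. It satisfies $|\phi(\tau)|^2\leq N({\rm Re}\,\tau)I(\tau)$.
The sub-mean value inequality for $\log|\phi|^2$ and Jensen's inequality for $\log I$ give
\[
\log\left|\int_Dg\,d\mu\right|^2\leq\frac{1}{|Q|}\int_Q\log|\phi(\tau)|^2d\tau\leq\frac{1}{|Q|}\int_Q\log N({\rm Re}\,\tau)\,d\tau.
\]
Taking the supremum over $g$ proves the lemma. \qed

\end{document}
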